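# Stable rationality of Fano threefolds over nonclosed fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that torsors under the intermediate Jacobian obstruct stable rationality. Over any field of characteristic zero, a prime Fano threefold of degree 18 or a smooth intersection of two quadrics in $\mathbf P^5$ is stably rational if and only if it is rational, unless its intermediate Jacobian has a special kind of real multiplication. In particular, there are smooth intersections of two quadrics in $\mathbf P^5_{\mathbf R}$ with connected real locus that are not stably rational. Over $\mathbf R$ we determine exactly which smooth intersections of two quadrics in $\mathbf P^5$ have a decomposition of the diagonal. These results answer questions of Colliot-Thélène, Pirutka and Scavia.

## 1. Introduction

Throughout, $k$ is a field of characteristic zero with absolute Galois group $G$, and a bar denotes base change to $\bar k$. For smooth projective varieties,
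$$\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{retract rational}\Rightarrow\text{universally }CH_0\text{-trivial}.$$
The last property means that $\deg:CH_0(X_K)\to\mathbf Z$ is bijective for every field $K\supset k$. It is equivalent to an integral decomposition of the diagonal (see [CTP, §1.1]).

### Previous results

There are eight families of geometrically rational Fano threefolds of geometric Picard rank one. In five of them, a rational point implies rationality [KP]. The other three are listed below. For each, the intermediate Jacobian $(J,\theta)$ has dimension $g$, and the Hilbert scheme $A$ of genus zero curves of degree $q$ is a $J$-torsor. We also attach a prime $p$ to each family.

| $X$ | description of $\bar X$ | $g$ | $q$ | $p$ |
|---|---|---|---|---|
| $V_4$ | intersection of two quadrics in $\mathbf P^5$ | 2 | 1 | 2 |
| $X_{16}$ | prime Fano threefold of degree 16 | 3 | 3 | 2 |
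| $X_{18}$ | prime Fano threefold of degree 18 | 2 | 2 | 3 |

Manin's rationality problem for these varieties has the following answer:
$$X\text{ is rational}\iff X(k)\neq\emptyset\text{ and }A(k)\neq\emptyset.\tag{1}$$
This is due to Hassett–Tschinkel for $X_{18}$ [HT1], to Hassett–Tschinkel and Benoist–Wittenberg for $V_4$ [HT2, BW2], and to Kuznetsov–Prokhorov for all three families [KP]. The proofs of necessity are specific to dimension three and do not address stable rationality.

Some stably irrational $V_4$ with rational points have been constructed by degeneration. See [HT2] and its appendix, and [CTPS] for examples with semialgebraically connected real locus over the real Puiseux series. Whether such examples exist over $\mathbf R$ is left open in [CTPS]. In the other direction, Tschinkel and Zhang found a $V_4$ that is stably rational over $\mathbf Q$ but irrational over $\mathbf R$ [TZ, Example 5.2]. We know of no earlier stably irrational $X_{18}$ with a rational point.

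### New results

Call a principally polarized abelian surface $(J,\theta)$ over $k$ **$p$-special** if there is a class $\eta\in NS(\bar J)^G$ with
$$p\nmid\theta\cdot\eta,\qquad p\mid\eta^2/2 .$$
Such a class is not a multiple of $\theta$. It places $J$ on a Humbert surface whose discriminant $(\theta\cdot\eta)^2-2\eta^2$ is $1$ modulo $8$ if $p=2$, and $1$ modulo $3$ if $p=3$. In particular, $J$ is not $p$-special if $\operatorname{End}_k(J)=\mathbf Z$.

**Theorem A.** *Let $X$ be a $V_4$ or an $X_{18}$ over $k$ whose intermediate Jacobian is not $p$-special. The following are equivalent:*

1. *$X$ is rational;*
2. *$X$ is stably rational;*
3. *$X$ is retract rational;*
4. *$X(k)\ne\emptyset$ and $X$ is universally $CH_0$-trivial;*
5. *$X(k)\ne\emptyset$ and $X$ contains a line (for $V_4$) or a conic (for $X_{18}$) over $k$.*

The example in [TZ] shows that the hypothesis on $J$ cannot be dropped for $V_4$. Theorem A follows from an obstruction that needs no hypothesis on $J$.

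**Theorem B.** *Let $X$ be a universally $CH_0$-trivial $V_4$, $X_{16}$ or $X_{18}$. Then either $A(k)\neq\emptyset$, or $A$ contains a curve $Z$ defined over $k$ with $\theta\cdot Z$ prime to $p$.*

The method applies in any Picard rank. For a geometrically rational threefold, each Galois-invariant curve class $\gamma$ determines a $J$-torsor $P_\gamma$. Let $w\in H^1(k,J)[2]$ be the class of the torsor of line bundles representing $\theta$.

**Theorem C.** *Let $X$ be a smooth projective geometrically rational threefold with $\operatorname{End}(\bar J)=\mathbf Z$, and let $g=\dim J$. If $X$ is universally $CH_0$-trivial, then the classes $[P_\gamma]$ form a cyclic group, and $(g-1)[P_\gamma]\in\{0,w\}$ for every $\gamma$.*

For $g=2$ we have $J=\operatorname{Pic}^0_C$ for a curve $C$, and the conclusion says that every $P_\gamma$ is isomorphic to some $\operatorname{Pic}^i_C$. In this case the entire torsor obstruction of [HT3, BW2] therefore obstructs stable rationality.

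Over $\mathbf R$, Theorem B has a converse for $V_4$. Let $\mathcal U$ be the open set of pairs of real quadratic forms in six variables that define a smooth threefold with no real line and with nonempty connected real locus.

**Theorem D.**

1. *A smooth intersection of two quadrics $X\subset\mathbf P^5_{\mathbf R}$ with no real line is universally $CH_0$-trivial if and only if $X(\mathbf R)$ is nonempty and connected and its surface of lines contains a curve, defined over $\mathbf R$, of odd $\theta$-degree.*
2. *In every connected component of $\mathcal U$, the very general member is not stably rational, and uncountably many stable birational types occur.*
3. *The universally $CH_0$-trivial members are dense in $\mathcal U$ for the Euclidean topology.*
4. *The threefold*
$$x_1^2+\dots+x_5^2=x_0^2,\qquad 5x_1^2+2(x_1x_2+x_2x_3+x_3x_4+x_4x_5)=0$$
*is smooth, has real locus $S^1\times S^2$, and is not stably rational over $\mathbf R$.*

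Together with [TZ], part (2) shows that stable rationality over $\mathbf R$ varies within a single real deformation class of geometrically rational threefolds.

Colliot-Thélène and Pirutka ask two questions about decompositions of the diagonal for quadric surface bundles over $\mathbf P^1_{\mathbf R}$ with geometrically integral fibres [CTP, §1.4]. The first is whether such a bundle can have connected real locus without being universally $CH_0$-trivial. Theorem D gives examples, since a $V_4$ with a point is birational to such a bundle. The next theorem answers the second.

**Theorem E.** *Let $F\in\mathbf R[u]$ be monic, separable, nonconstant and positive on $\mathbf R$. Every smooth projective model of $x^2+y^2+z^2=uF(u)$ is universally $CH_0$-trivial.*

Special cases are proved in [CTP]. The analogous statement fails over the real Puiseux series [BP].

Finally, Proposition 6.1 gives threefolds $X_{18}$ over $\mathbf Q$ that are unirational but not stably rational. We do not decide stable rationality on the whole $p$-special locus, and for $X_{16}$ we obtain only necessary conditions.

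## 2. Torsors and families of curves

For a smooth projective geometrically connected curve $D$, write $J_D=\operatorname{Pic}^0_D$ and $\delta_D=[\operatorname{Pic}^1_D]\in H^1(k,J_D)$. For a torsion element $x$ of an abelian group, $x_p$ denotes its $p$-primary component. Restriction to an extension of degree prime to $p$ is injective on $p$-primary Galois cohomology.

### 2.1. Line bundles on torsors

Let $B$ be an abelian variety and let $\eta\in NS(\bar B)^G$. Define $\lambda_\eta:B\to B^\vee$ by $b\mapsto L_b\otimes L^{-1}$, where $L$ has class $\eta$ and $L_b$ is its direct image under translation by $b$. For a $B$-torsor $T$ we have $NS(\bar T)=NS(\bar B)$, and $\operatorname{Pic}^\eta_T$ is a $B^\vee$-torsor.

**Lemma 2.1.** (a) *We have $[\operatorname{Pic}^\eta_T]=[\operatorname{Pic}^\eta_B]+\lambda_\eta[T]$.*

(b) *For a morphism $j:D\to T$, the homomorphism $j^*:B^\vee\to J_D$ sends $[\operatorname{Pic}^\eta_T]$ to $(\deg j^*\eta)\,\delta_D$.*

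*Proof.* For $x\in T(\bar k)$, let $\rho_x:\bar B\to\bar T$ be $b\mapsto x+b$. The map
$$T\times\operatorname{Pic}^\eta_B\to\operatorname{Pic}^\eta_T,\qquad (x,L)\mapsto\rho_{x*}L$$
is Galois-equivariant and is $B^\vee$-equivariant in $L$. Replacing $x$ by $x+b$ adds $\lambda_\eta(b)$. This proves (a). For (b), pullback is a morphism $\operatorname{Pic}^\eta_T\to\operatorname{Pic}^{\deg j^*\eta}_D$ that is equivariant for $j^*$. ∎

Let $(J,\theta)$ be principally polarized. Identify $J^\vee$ with $J$ through $\lambda_\theta$, and put $w=[\operatorname{Pic}^\theta_J]$. The symmetric line bundles of class $\theta$ form a $J[2]$-torsor, so $2w=0$. For the Jacobian of a curve $C$ of genus $g$, the theta divisor on $\operatorname{Pic}^{g-1}_C$ gives $w=(g-1)\delta_C$.

A morphism $j:D\to T$ to a $J$-torsor induces $f:J_D\to J$. Under our identification, $j^*$ is the adjoint $f^\dagger:J\to J_D$ of $f$ for the two polarizations. Put $t=\deg j^*\theta$. Then
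$$f^\dagger([T]+w)=t\,\delta_D,\qquad \operatorname{tr}\big(ff^\dagger\mid H_1(\bar J)\big)=2t.\tag{2}$$
The first formula is Lemma 2.1. The second is the usual trace formula [BL, Ch. 5].

### 2.2. Intermediate Jacobians

Let $X$ be a smooth projective geometrically rational threefold. By [BW1] and [BW2, Theorem 3.1], its intermediate Jacobian $(J,\theta)$ is defined over $k$, and there is an exact sequence of $G$-modules
$$0\to J(\bar k)\to CH^2(\bar X)\to NS^2(\bar X)\to0,$$
with $NS^2(\bar X)$ finitely generated. The fibre over $\gamma\in NS^2(\bar X)^G$ is the torsor $P_\gamma$. The map $\gamma\mapsto[P_\gamma]$ is additive.

A *family* is a smooth projective geometrically connected curve $D$ together with a class $\Gamma\in CH^2(D\times X)$. It defines Galois-equivariant homomorphisms
$$\Gamma_*:\operatorname{Pic}(\bar D)\to CH^2(\bar X),\qquad\Gamma^*:CH^2(\bar X)\to\operatorname{Pic}(\bar D).$$
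Let $\gamma(\Gamma)$ be the class of a fibre. The first map gives a morphism $D\to P_{\gamma(\Gamma)}$ and a homomorphism $f:J_D\to J$.

The second map restricts on $J$ to $\pm f^\dagger$, with a sign independent of the family. Indeed, over $\mathbf C$ the two maps are adjoint for the cup products that define the polarizations. Put $e_\Gamma(\gamma)=\pm\deg\Gamma^*\gamma$, with the same sign. Equivariance gives
$$f(\delta_D)=[P_{\gamma(\Gamma)}],\qquad f^\dagger[P_\gamma]=e_\Gamma(\gamma)\,\delta_D.\tag{3}$$
For fixed $D$, the data $f$, $\gamma(\Gamma)$ and $e_\Gamma$ are additive in $\Gamma$.

## 3. Factoring through curves

Call $R\in CH^3(X\times X)$ *negligible* if it is supported on $\Sigma\times X$ for a proper closed subset $\Sigma\subset X$. The next lemma adapts an idea of Voisin [V1] and Shen [Sh], keeping track of fields of definition.

**Lemma 3.1.** *If $R$ is negligible, then*
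$$R\circ{}^tR=\sum_i n_i\,\Gamma_i\circ{}^t\Gamma'_i,$$
*where $n_i\in\mathbf Z$, and $(D_i,\Gamma_i)$ and $(D_i,\Gamma'_i)$ are families with the same base curve, defined over a finite extension $k_i/k$. In the composition, $D_i$ is regarded as a $k$-variety.*

*Proof.* The first projection of a component of $R$ has dimension at most two. Resolve this projection, and lift the component birationally to the product of the resolution with $X$. Multiplying the resolution by a projective space if necessary, we may assume it is a surface.

Taking a disjoint union, we obtain a smooth projective surface $S$, a morphism $\nu:S\to X$, and $R'\in CH^2(S\times X)$ with $R=(\nu\times1)_*R'$. Hence
$$R\circ{}^tR=R'\circ\Xi\circ{}^tR',\qquad \Xi=(\nu\times\nu)^*\Delta_X\in CH_1(S\times S).$$
Normalize the components of a cycle representing $\Xi$. This gives $\Xi=\sum n_i(a_i,b_i)_*[D_i]$, where $D_i$ is a connected smooth projective curve and $a_i,b_i:D_i\to S$ are morphisms. Let $k_i$ be the field of constants of $D_i$, and put $\Gamma_i=(b_i\times1)^*R'$ and $\Gamma_i'=(a_i\times1)^*R'$. ∎

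On $CH^2(\bar X)$, the correspondence $\Gamma_i\circ{}^t\Gamma_i'$ acts as the sum of the $[k_i:k]$ conjugates of $\Gamma_{i*}\Gamma_i'^*$.

If $X$ is universally $CH_0$-trivial, then $\Delta_X=X\times z+R$, with $z$ a zero-cycle and $R$ negligible. Both $X\times z$ and its transpose kill 1-cycles. In this case, therefore,
$$R\circ{}^tR\text{ acts as the identity on }CH^2(\bar X).\tag{4}$$

## 4. Proofs of Theorems A and B

Let $X$ be in the table. Degree identifies $NS^2(\bar X)$ with $\mathbf Z$. Put $\tau=[P_1]$. Besides (1), we use two facts from [KP, §§7–9].

* The Abel–Jacobi map $A\to P_q$ is an isomorphism.
* Over $\bar k$, the Hilbert scheme of genus zero curves of degree $p$ is a rationally connected fibration over a curve of genus $g$. The Abel–Jacobi map identifies the Jacobian of this curve with $\bar J$.

The image of the second Hilbert scheme is therefore a smooth curve $C\subset P_p$, defined over $k$, for which $J_C\to J$ is an isomorphism. This isomorphism sends $\delta_C$ to $p\tau$. Thus $p(2g-2)\tau=0$, and in all three cases $[A]=q\tau$ generates the $p$-primary part of $\langle\tau\rangle$.

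**For the rest of this section assume $A(k)=\emptyset$.** Then $\tau_p$ has order $p^a$ with $a\ge1$, and $(\delta_C)_p$ has order $p^{a-1}$. Lemma 2.1(b), applied to $C\subset P_p$, gives
$$p^{a-1}[\operatorname{Pic}^\eta_{P_p}]_p=0\quad\text{for every }\eta\in NS(\bar J)^G.\tag{5}$$
For $\eta=\theta$ the class in brackets is $p\tau+w$. Hence $p^{a-1}w_p=0$.

For a family $(D,\Gamma)$, write $d(\Gamma)=\gamma(\Gamma)\in\mathbf Z$ and $e(\Gamma)=e_\Gamma(1)$. Thus $d$ is the degree of the curves in the family. Up to sign, $e$ is the class in $\operatorname{Pic}(\bar X)=\mathbf Z$ of the surface they sweep out.

**Lemma 4.1.** *Suppose that over an extension $k'/k$ of degree prime to $p$ there is a family with $d$ and $e$ both prime to $p$. Then $A$ contains a curve over $k$ of $\theta$-degree prime to $p$.*

*Proof.* Work over $k'$ and put $\delta=\delta_D$. By (3), $f\delta=d\tau$ and $f^\dagger\tau=e\delta$. So $\delta_p$ has order exactly $p^a$.

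Let $t$ be the $\theta$-degree of $D\to P_d$. By (2),
$$t\,\delta_p=de\,\delta_p+f^\dagger w_p.$$
The first term on the right has order $p^a$, and the second is killed by $p^{a-1}$. Hence $p\nmid t$.

Choose $n$ prime to $p$ with $nd\tau=q\tau$. Multiplication by $n$ gives a morphism $P_d\to P_{nd}\simeq A$. The push-forward of $D$ to $A_{k'}$, and then to $A$, is a 1-cycle of $\theta$-degree $[k':k]n^2t$. One of its components has degree prime to $p$. ∎

**Proposition 4.2.** *Let $R$ be negligible. If $R\circ{}^tR$ acts on $NS^2(\bar X)=\mathbf Z$ by an integer prime to $p$, then $A$ contains a curve over $k$ of $\theta$-degree prime to $p$.*

*Proof.* By Lemma 3.1, this integer is
$$\pm\sum_i n_i[k_i:k]\,d(\Gamma_i)\,e(\Gamma_i').$$
So for some $i$, the numbers $[k_i:k]$, $d(\Gamma_i)$ and $e(\Gamma'_i)$ are all prime to $p$. If $p\nmid e(\Gamma_i)$, apply Lemma 4.1 to $\Gamma_i$. If $p\nmid d(\Gamma'_i)$, apply it to $\Gamma'_i$. Otherwise apply it to $\Gamma_i+\Gamma'_i$. ∎

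Proposition 4.2 and (4) prove **Theorem B**.

**Lemma 4.3.** *If $g=2$ and $A$ contains a curve $Z$ over $k$ with $p\nmid\theta\cdot Z$, then $J$ is $p$-special.*

*Proof.* Let $\eta$ be the class of the divisor $Z$. Then $\operatorname{Pic}^\eta_A$ has a rational point. Since $p-q=1$ in both cases, Lemma 2.1(a) gives $[\operatorname{Pic}^\eta_{P_p}]=\lambda_\eta\tau$.

If $p\nmid\eta^2/2$, then $\lambda_\eta$ is an isogeny of degree $(\eta^2/2)^2$, which is prime to $p$. So $\lambda_\eta\tau_p$ has order $p^a$, contradicting (5). ∎

Theorem B and Lemma 4.3 show that condition 4 of **Theorem A** implies condition 5. Condition 5 implies rationality by (1), and the other implications are standard. ∎

The same argument compares stable birational types. Voisin [V2] proves a statement of this kind for complex threefolds with no cohomological decomposition of the diagonal.

**Proposition 4.4.** *Let $X$ be a $V_4$ or an $X_{18}$ with $A(k)=\emptyset$ and $\operatorname{End}_k(J)=\mathbf Z$. Let $X'$ be a smooth projective geometrically rational threefold, stably birational to $X$, with intermediate Jacobian $J'$. Then there are homomorphisms $J\to J'\to J$ whose composite is multiplication by an integer prime to $p$.*

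*Proof.* The maps $X\to X\times\mathbf P^r\dashrightarrow X'\times\mathbf P^r\to X'$ define a correspondence $U\in CH^3(X\times X')$. Define $U'$ similarly in the other direction. Then $U'\circ U$ is the identity on $CH_0(X_K)$ for all $K$. Applying this to the generic point shows that $R=\Delta_X-U'\circ U$ is negligible.

Let $R$ act on $J$ by $m\in\mathbf Z$. By adjunction, ${}^tR$ also acts by $m$. If either correspondence multiplies degrees by $c$, then Galois equivariance gives $m\tau=c\tau$, so $c\equiv m\pmod p$. Since $J$ is not $p$-special, Proposition 4.2 and Lemma 4.3 give $p\mid m^2$. Thus $U'\circ U$ acts on $J$ by $1-m$, which is prime to $p$. ∎

## 5. Proof of Theorem C

Fix any prime $p$. Apply Lemma 3.1 to a decomposition of the diagonal. The endomorphisms $b_i=f_if_i'^\dagger$ are integers, so (4) gives
$$\sum_i n_i[k_i:k]\,b_i=\pm1.$$
Choose $i$ with $[k_i:k]b_i$ prime to $p$. Work over $k_i$ and drop the index. Taking adjoints, we have $b=ff'^\dagger=f'f^\dagger$.

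Let $\mathcal T$ be the $p$-primary part of the finite group of classes $[P_\gamma]$ over this field. By (3), it contains $\xi=(f\delta_D)_p$ and $\xi'=(f'\delta_D)_p$. For every invariant class $\gamma$,
$$b[P_\gamma]=ff'^\dagger[P_\gamma]=e_{\Gamma'}(\gamma)\,f\delta_D .$$
So $\xi$ generates $\mathcal T$.

Suppose $\xi\ne0$. Put $e=e_\Gamma(\gamma(\Gamma))$ and $m=ff^\dagger\in\mathbf Z$. Again by (3),
$$b\xi=f'f^\dagger\xi=e\xi',\qquad m\xi=ff^\dagger\xi=e\xi .$$
The first equality shows that $p\nmid e$, and the second then shows that $p\nmid m$.

By the trace formula in (2), the map $D\to P_{\gamma(\Gamma)}$ has $\theta$-degree $gm$. Applying $f$ to the first formula in (2) gives
$$m(\xi+w_p)=gm\,\xi .$$
Hence $(g-1)\xi=w_p$.

In either case, $\mathcal T$ is cyclic and $(g-1)\mathcal T\subset\langle w_p\rangle$. Restriction from $k$ is injective on $p$-primary classes, so the same conclusions hold over $k$. Since $p$ was arbitrary, the theorem follows. ∎

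For example, an $X_{16}$ with $\operatorname{End}(\bar J)=\mathbf Z$ has $w=2\delta_C=4\tau$. If it is stably rational, then $2\tau\in\{0,4\tau\}$, so $2\tau=0$.

## 6. Examples

We use Zarhin's theorem [Z]: in characteristic zero, if a polynomial $h$ of degree $n\geq5$ has Galois group $\mathfrak S_n$, then the Jacobian of $y^2=h(t)$ has geometric endomorphism ring $\mathbf Z$.

For $V_4=\{q_1=q_2=0\}$, the curve $C$ of §4 is the curve $y^2=-\det(tq_1-q_2)$ of rulings of the quadrics in the pencil. The isomorphism $J_C\simeq J$ respects the polarizations [BW2, §4; KP, §9].

**Proof of Theorem D(4).** Take $q_1=x_1^2+\dots+x_5^2-x_0^2$, and let $q_2$ be the second form. Then $-\det(tq_1-q_2)=t\chi(t)$, where
$$\chi(t)=t^5-5t^4-4t^3+15t^2+3t-5 .$$
Modulo 2, this is the irreducible polynomial $t^5+t^4+t^2+t+1$. Modulo 5, it factors as $t(t-1)(t+1)(t^2-3)$. Its Galois group therefore contains a 5-cycle and a transposition, and equals $\mathfrak S_5$.

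The discriminant $t\chi(t)$ has six distinct roots, so $X$ is smooth. After the substitution $t\mapsto1/t$, Zarhin's theorem gives $\operatorname{End}(\bar J)=\mathbf Z$.

The form $q_2$ is nondegenerate on $\mathbf R^5$ and vanishes on the $(x_2,x_4)$-plane. Its signature is therefore $(3,2)$ up to sign. Its cone meets the unit sphere in $X(\mathbf R)\simeq S^1\times S^2$. The sphere contains no line, so Theorem A applies. ∎

**Proof of Theorem D(2).** Endomorphism rings inject under specialization. By the preceding example, $\operatorname{End}(\bar J)=\mathbf Z$ whenever the coefficients of $(q_1,q_2)$ are algebraically independent over $\mathbf Q$. By Theorem A, such members of $\mathcal U$ are not stably rational.

By Proposition 4.4, two such members that are stably birational have isogenous Jacobians. An isogeny class contains only countably many principally polarized surfaces, so it corresponds to a subset of $\mathcal U$ of measure zero. Each component therefore contains uncountably many stable birational types. ∎

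**Proposition 6.1.** *There exist a prime $\ell$ and a threefold $X_{18}$ over $\mathbf Q$ that is unirational over $\mathbf Q$ but not stably rational over $\mathbf Q_\ell$.*

*Proof.* Write the split Lie algebra of type $G_2$ as $\mathfrak g=\mathfrak{sl}_3\oplus V\oplus V^\vee$, and identify it with its dual. Let $W\subset\mathbf P(\mathfrak g)$ be the adjoint fivefold. Its smooth linear sections of codimension two are threefolds $X_{18}$.

The torus-fixed points of $W$ are the long root lines, which lie in $\mathbf P(\mathfrak{sl}_3)$. By Borel's fixed point theorem, $W$ is disjoint from $\mathbf P(V\oplus V^\vee)$. By Bertini's theorem, $X_\Pi=W\cap\mathbf P(\Pi^\perp)$ is then smooth for a general two-dimensional subspace $\Pi\subset\mathfrak{sl}_3$.

The centre $\mu_3\subset SL_3$ acts on $X_\Pi$. Its fixed locus $E_\Pi$ is a general codimension two section of the flag threefold $W\cap\mathbf P(\mathfrak{sl}_3)$, hence a smooth curve of genus one.

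*Choice of $\Pi$.* Geometrically, $J$ is the Jacobian of the double cover of $\mathbf P(\Pi)$ branched along the sextic hypersurface dual to $W$ [Ku, §6.4; KP, §9]. An element of the Cartan subalgebra killed by a long root defines a hyperplane tangent to $W$. The invariant sextic therefore restricts on the Cartan subalgebra to a multiple of the product of the long roots. So it restricts on $\mathfrak{sl}_3$ to the discriminant of the characteristic polynomial, up to a nonzero scalar.

This discriminant is absolutely irreducible, so its restriction to the generic line has Galois group $\mathfrak S_6$. The variety of pairs $(\Pi,x)$ with $x\in E_\Pi$ is a Grassmann bundle over the flag threefold, hence is rational. Its generic fibre over the space of all $\Pi$ is geometrically irreducible, so the Galois group over its function field is still $\mathfrak S_6$. By Hilbert irreducibility and Zarhin's theorem, we can choose a general $\Pi$ over $\mathbf Q$ with $E_\Pi(\mathbf Q)\ne\emptyset$ and $\operatorname{End}(\bar J)=\mathbf Z$.

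*The action on conics.* For a generator $\sigma$ of $\mu_3$, the Lefschetz formula reads $0=4-\operatorname{tr}(\sigma\mid H^3)$. So $\mu_3$ acts trivially on $J$ and by translations on $A$.

The action on $A$ is nontrivial. Otherwise, each of the nine conics through a general point [HT1, §2.2] would contain the orbit of that point. These conics would then be coplanar. This is impossible, since $X_\Pi$ is an intersection of quadrics containing no plane. We thus obtain an embedding $\mu_3\subset J$.

*Twisting.* Choose a prime $\ell\neq3$ of good reduction for $J$ with $A(\mathbf Q_\ell)\neq\emptyset$. All but finitely many primes qualify. Let $X$ be the twist of $X_\Pi$ by the class of $\ell$ in $H^1(\mathbf Q,\mu_3)=\mathbf Q^*/\mathbf Q^{*3}$. It contains $E_\Pi$, so it has a rational point and is unirational [KP, Theorem 1.1].

The kernel of $H^1(\mathbf Q_\ell,\mu_3)\to H^1(\mathbf Q_\ell,J)$ is the image of $(J/\mu_3)(\mathbf Q_\ell)$. By good reduction, it consists of unramified classes. The class of $\ell$ is ramified, so the twisted surface of conics has no $\mathbf Q_\ell$-point. Theorem A applies. ∎

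## 7. Decompositions of the diagonal over the reals

Write $A_0$ for the degree zero part of $CH_0$. We use Witt's theorem [Wi]: a quadratic form of rank at least three over the function field of a real curve is isotropic if it is isotropic at almost all real points of the curve.

### 7.1. Quadric surface bundles

Let $\pi:Q\to\mathbf P^1_{\mathbf R}$ be a quadric surface bundle with smooth total space and geometrically integral fibres, not all smooth. The lines in its fibres form a smooth conic bundle $Y\to C$ over the discriminant double cover $C\to\mathbf P^1$. Let $\alpha\in\operatorname{Br}(C)$ be the corresponding quaternion class.

Let $K\supset\mathbf R$ be a field and let $z$ be a zero-cycle of degree zero on $Q_K$. Write $\pi_*z=\operatorname{div}(h)$. Colliot-Thélène and Skorobogatov ([CTS]; see [CTP, Théorème 2.4]) prove that $(h)\cup\alpha\in H^3(K(C),\mathbf Z/2)$ is unramified, and that
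$$[z]=0\iff h\in K^*\cdot\operatorname{Nrd}(\alpha_{K(C)})\iff(h)\cup\alpha\in K^*\cup\alpha.\tag{6}$$
Here $\operatorname{Nrd}$ denotes the group of nonzero reduced norms. In particular, $2A_0(Q_K)=0$.

The proof of the next lemma uses the étale approach to nilpotence of Rosenschon and Sawant [RS].

**Lemma 7.1.** *Let $X$ be smooth, projective and birational to $Q$. If $\varepsilon\in CH^3(X\times X)$ acts as zero on $H^*(X(\mathbf C),\mathbf Z/2)$, then $\varepsilon^6$ kills $A_0(X_K)$ for every $K\supset\mathbf R$.*

*Proof.* The incidence correspondence between points and lines gives a map $A_0(Q_K)\to CH_0(Y_K)$. We first check that it is injective.

Move $z$ into the smooth fibres. Its image in $Y_K$ pushes forward to the divisor of $h$ on $C_K$. Suppose this image is a sum of divisors of functions on curves in $Y_K$. Then, up to a constant, $h$ is a product of norms from function fields of curves dominating $C_K$. These fields split $\alpha$, so their norms are reduced norms. By (6), $[z]=0$.

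By birational invariance of $CH_0$, we obtain $\iota\in CH^2(X\times Y)$ inducing an injection $A_0(X_K)\to CH^2(Y_K)$.

Let $z\in A_0(X_K)$. Since $2z=0$, it is the Bockstein of a motivic cohomology class $\tilde z\in H^5_M(X_K,\mathbf Z/2(3))$. Correspondences commute with the Bockstein and with étale realization. By hypothesis, $\varepsilon$ acts as zero on the $E_2$-page of the Hochschild–Serre spectral sequence of $X_K$. Hence $\varepsilon^6$ kills $H^5_{\text{ét}}(X_K,\mathbf Z/2)$.

It follows that $\iota\varepsilon^6\tilde z$ lies in the kernel of
$$H^3_M(Y_K,\mathbf Z/2(2))\to H^3_{\text{ét}}(Y_K,\mathbf Z/2).$$
This map is injective by the Beilinson–Lichtenbaum theorem in weight two [Voe]. Taking Bocksteins gives $\iota\varepsilon^6z=0$, and hence $\varepsilon^6z=0$. ∎

### 7.2. Moving a correspondence away from a real component

Let $C$ be a smooth projective geometrically connected real curve, let $C_0$ be a component of $C(\mathbf R)$, and let $c_0\in C_0$. Let
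$$N\subset J_C(\mathbf R)=\operatorname{Pic}^0(C)$$
be the subgroup of classes whose real line bundle is topologically trivial on the circle $C_0$. Equivalently, these are the classes of divisors with an even number of points on $C_0$, counted with multiplicity. The index of $N$ is at most two.

The following lemma is an approximation argument in the style of Bröcker's EPT theorem.

**Lemma 7.2.** *Let $\psi\in\operatorname{End}_{\mathbf R}(J_C)$ satisfy $\psi(J_C(\mathbf R))\subset N$. There are a smooth irreducible curve $E\subset C\times C$, dominating both factors, and a divisor $M$ on $C$ such that:*

* *$\operatorname{pr}_2(E(\mathbf R))$ is disjoint from $C_0$;*
* *for every field $K\supset\mathbf R$ and every $c\in C(K)$, the fibre $E_c$ of $\operatorname{pr}_1$ has class $\psi(c-c_0)+2M$.*

*Proof.* The morphism $c\mapsto\psi(c-c_0)$ defines a line bundle $L$ on $C\times C$ that is trivial on $C\times\{c_0\}$. By hypothesis, its real line bundle is also trivial on $\{c\}\times C_0$ for every real point $c$. Its first Stiefel–Whitney class therefore vanishes on each torus of $\Sigma=C(\mathbf R)\times C_0$. So it has a nowhere vanishing continuous section $s$ on $\Sigma$.

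Embed $C\times C$ by a bundle $\mathcal O(1)=\mathcal O(M_0)\boxtimes\mathcal O(M_0)$, and let $\rho$ be the sum of the squares of the coordinates. Choose $m$ such that $L(2m)$ is very ample, and let $s_1,\dots,s_r$ be a basis of its sections. On $\Sigma$ we can write $s=\sum h_is_i/\rho^m$ with continuous functions $h_i$.

By the Stone–Weierstrass theorem, the $h_i$ can be uniformly approximated by functions $F_i/\rho^n$, where the $F_i$ are forms of degree $2n$. For a close enough approximation, the section $\sum F_is_i$ of $L(2m+2n)$ has no zero on $\Sigma$. By Bertini's theorem, a nearby real section has smooth irreducible zero locus $E$, still disjoint from $\Sigma$. Take $M=(m+n)M_0$. ∎

### 7.3. Proof of Theorem E

The standard model is a bundle $Q$ as in §7.1. It has a real point, its discriminant curve is $C:v^2=-uF(u)$, and $\alpha=(-1,-1)$ [CTP, §3]. Since $C(\mathbf R)$ is a single circle, $N=J_C(\mathbf R)$.

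Apply Lemma 7.2 with $\psi=1$. The resulting curve $E$ has no real points, so $(-1,-1)$ vanishes over $\mathbf R(E)$ by Witt's theorem.

Let $\xi=(h)\cup(-1,-1)$ be an unramified class on $C_K$. Over $K'=K(C)$, evaluation of $\xi$ defines a homomorphism $CH_0(C_{K'})\to H^3(K',\mathbf Z/2)$ [Me]. It sends the generic point $c\in C(K')$ to $\xi$. Moreover,
$$c-c_0=E_c-2M\quad\text{in }CH_0(C_{K'}).$$
The residue fields of the points of $E_c$ contain $\mathbf R(E)$, so $\xi$ vanishes on $E_c$. It also vanishes on $2M$. Hence $\xi=\xi(c_0)$, which belongs to $K^*\cup(-1,-1)$. By (6), $A_0(Q_K)=0$ for every $K$. ∎

### 7.4. Proof of Theorem D(1)

If $X$ is universally $CH_0$-trivial, then $X(\mathbf R)$ is nonempty and connected by [CTI], and Theorem B provides the curve.

Conversely, suppose that $X(\mathbf R)$ is nonempty and connected, that $A(\mathbf R)=\emptyset$, and that $Z\subset A$ is an integral curve of odd $\theta$-degree $t$. We construct two families whose combined action on $H^2\oplus H^3\oplus H^4$ is the identity modulo two.

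**Step 1: the quadric bundle.** Fix $x\in X(\mathbf R)$. The lines through $x$ on the quadrics of the pencil form a bundle $\pi:Q\to\mathbf P^1$ as in §7.1. It is birational to $X$, because the line joining $x$ to a general point of $X$ lies on exactly one quadric of the pencil.

The discriminant curve of $\pi$ is the curve $C$ of rulings. The surface $Y$ parametrizes planes through $x$ on the quadrics of the pencil. Each such plane cuts a conic on $X$, and the Abel–Jacobi map of these conics is $Y\to C\subset P_2$. We identify $J_C$ with $J$.

By birational invariance, $Q(\mathbf R)$ is nonempty and connected. Its image is not all of $\mathbf P^1(\mathbf R)$. Otherwise $\pi$ would have a section by Witt's theorem, and $X$ would be rational, contrary to (1).

The fibres without real points therefore lie over a single open arc, whose endpoints are branch points of $C$. The points of $C(\mathbf R)$ over the closure of this arc form one component $C_0$. A smooth real quadric surface with real rulings either is split or has no real point. Thus, for $c\in C(\mathbf R)$,
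$$Y_c(\mathbf R)=\emptyset\iff c\in C_0.$$
Define $N$ using this component. Since $C$ has a real point, $w=\delta_C=0$.

**Step 2: a family of lines.** The curve $Z$ is geometrically integral because $t$ is odd. Let $D$ be its normalization and let $\Gamma$ be the family of lines over $D$. Then $d(\Gamma)=1$ and $D(\mathbf R)=\emptyset$.

The class $\tau$ has order two. By (2) and (3),
$$f\delta_D=\tau,\qquad e(\Gamma)\,\delta_D=f^\dagger\tau=t\,\delta_D .$$
So $e(\Gamma)$ is odd, and $\varphi=ff^\dagger$ satisfies $\varphi\tau=\tau$.

As a symmetric endomorphism of an abelian surface with trace $2t$ on $H_1$, the map $\varphi$ satisfies $\varphi^2-t\varphi+n=0$ for some integer $n$ [BL, Ch. 5]. Applying this relation to $\tau$ shows that $n$ is even. Hence $\varphi$ and $\psi=1-\varphi$ are idempotent modulo $2\operatorname{End}_{\mathbf R}(J)$.

**Step 3: $\psi(J(\mathbf R))\subset N$.** Recall that the identity component $J(\mathbf R)^0$ is the image of the norm map from $J(\mathbf C)$.

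Let $y\in N$. The difference of two points of $C_0$ lies in $J(\mathbf R)^0$, so its class is a norm. The divisor $2c_0$ is also a norm. Thus $y$ is represented by the norm of a complex divisor plus a combination of real points outside $C_0$. This divisor lifts to a zero-cycle on $Y$. Consequently, $y$ is the class of a 1-cycle on $X$ defined over $\mathbf R$.

Applying $\Gamma^*$ shows that $f^\dagger y$ is represented by a real divisor of degree zero on $D$. Since $D(\mathbf R)=\emptyset$, this divisor is a norm. Hence $\varphi(y)\in J(\mathbf R)^0$.

So $\varphi$ kills the subgroup $N/J(\mathbf R)^0$ of the $\mathbf F_2$-vector space $\pi_0(J(\mathbf R))$. This subgroup has index at most two. On the other hand, $\pi_0(J(\mathbf R))$ is functorially dual to $H^1(\mathbf R,J)$ [Mi, I.3.7]. Since $\varphi$ is symmetric and $\varphi\tau\neq0$, it is nonzero on $\pi_0(J(\mathbf R))$. Its kernel there is therefore exactly $N/J(\mathbf R)^0$. By idempotence, this kernel is the image of $\psi$.

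**Step 4: a second family.** Apply Lemma 7.2 to $\psi$. By Step 1 and Witt's theorem, $\operatorname{pr}_2:E\to C$ lifts to $Y$. Pull the family of conics back to $E$, and push it forward along $\operatorname{pr}_1$. We obtain $\Lambda\in CH^2(C\times X)$ that induces $\psi$ on $J$ and has $d(\Lambda)$ even.

For any family $\Gamma$, the correspondence $\Gamma\circ{}^t\Gamma$ acts as zero on $H^0$ and $H^6$, as $\pm de$ on $H^2$ and $H^4$, and as $\pm ff^\dagger$ on $H^3(X(\mathbf C),\mathbf Z)=H_1(J(\mathbf C),\mathbf Z)$. The cohomology of $X(\mathbf C)$ is torsion-free, and $\varphi+\psi^2\equiv1\pmod2$. Therefore
$$\varepsilon=\Delta_X-X\times x-x\times X-\Gamma\circ{}^t\Gamma-\Lambda\circ{}^t\Lambda$$
acts as zero on $H^*(X(\mathbf C),\mathbf Z/2)$.

The correspondences ${}^t\Gamma$ and ${}^t\Lambda$ send zero-cycles to codimension two cycles on curves, which are zero. So $\varepsilon$ acts as the identity on $A_0(X_K)$. By Lemma 7.1, $A_0(X_K)=0$ for every $K$. ∎

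### 7.5. Proof of Theorem D(3)

Let $X\in\mathcal U$. By the standard description of real principally polarized abelian varieties [GH, §9], we can write
$$J(\mathbf C)=\mathbf C^2/(\mathbf Z^2+\Omega\mathbf Z^2),\qquad\Omega=\tfrac12M+iS,$$
with the usual complex conjugation. Here $M$ is an integral symmetric matrix and $S$ is a real positive definite matrix. The cohomology of the lattice gives
$$H^1(\mathbf R,J)=\mathbf Z^2/(2\mathbf Z^2+M\mathbf Z^2).$$
Since $\tau\ne0$, the matrix $M$ has rank at most one modulo two. After changing bases, we may assume that $M=\operatorname{diag}(0,m)$ with $m\in\{0,1\}$, and that $\tau$ is the class of the first basis vector.

Under small deformations of $X$, both $M$ and $\tau$ stay constant, while $S$ ranges over an open set. Indeed, the map from smooth pencils to binary sextics is a submersion, and the period map in genus two is étale.

By weak approximation, after an arbitrarily small deformation we may assume that $S$ has entries in $\mathbf Z_{(2)}$ and that $S\equiv I\pmod2$. Choose an odd integer $r$ with $rS$ integral, and put
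$$B=rS\operatorname{diag}(0,1).$$
Then $BS=SB^t$ and $B\equiv\operatorname{diag}(0,1)\pmod 2$. So $B\Omega-\Omega B^t=\frac12(BM-MB^t)$ is integral. Thus $B$ defines a symmetric real endomorphism $\psi$ of $J$ with $\psi\tau=0$.

The equality $\psi\tau=0$ gives a real morphism $u:A\to J$ inducing $\psi$. Since $C$ has a real point by Step 1 of §7.4, there is a real theta divisor $\Theta\subset J$. The line bundle $u^*\mathcal O(\Theta)$ has $\theta$-degree $\operatorname{tr}(B^2)$, which is odd. Some component of a real divisor representing it therefore has odd degree, and Theorem D(1) applies. ∎
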